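\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{$k$-chromatic graphs with Ramsey number $o(R(k))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H os asked whether the Ramsey number of every $k$-chromatic graph is at least a constant multiple of the Ramsey number of $K_k$. We show that it can be smaller by a power of $k$, for a set of $k$ of positive lower density.
\end{abstract}

\maketitle

\section{Introduction}
The Ramsey number $R(G)$ of a graph $G$ is the least $N$ for which every red/blue colouring of the edges of $K_N$ has a monochromatic copy of $G$. We write $R(k)$ for $R(K_k)$.

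\begin{theorem}\label{t:main}
There is a constant $c>0$ such that, for all $k$ in a set of positive lower density, some graph $G$ with chromatic number $k$ satisfies
\[ R(G)\le k^{-c}R(k). \]
\end{theorem}

Erd\H os conjectured that $R(G)\ge R(k)$ whenever $\chi(G)=k$. Faudree and McKay~\cite{FM} refuted this for $k=4$: the wheel with six vertices has Ramsey number $17$, while $R(4)=18$. We know of no earlier counterexample with $k>4$. Erd\H os~\cite{Er95} then asked whether $R(G)>\delta R(k)$ always holds for some absolute $\delta>0$; see also \cite{Chung} and \cite[Problem~87]{Bloom}. By Theorem~\ref{t:main} the answer is no, and the original conjecture fails for infinitely many~$k$.

A polynomial saving is all that can be expected at present. A $k$-chromatic graph has a subgraph of minimum degree at least $k-1$, so a random colouring gives $R(G)=\Omega(2^{k/2})$, as Wigderson observed (see~\cite{Bloom}). A saving of larger order than $k$ would therefore improve the order of Erd\H os's bound $R(k)=\Omega(k2^{k/2})$~\cite{Er47}. Erd\H os also asked the weaker question whether $R(G)>(1-\delta)^kR(k)$ for each $\delta>0$ and all large $k$. We do not settle that one.

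Our graph is obtained by gluing many copies of $K_m$, with $m$ slightly less than $k$, to a common set of smaller cliques. The proof compares $R(G)$ directly with $R(m)$, so it does not need the true growth rate of $R(m)$. It also does not identify the values of $k$ in the theorem.

\section{Outline of the proof of Theorem \ref{t:main}}
Logarithms have base $2$, and $[m]=\{1,\ldots,m\}$. For nonempty vertex sets $A,B$ in a coloured complete graph, $d(A,B)$ is the proportion of pairs $(x,y)\in A\times B$ that are red edges, and $d(x,B)=d(\{x\},B)$. The sets may overlap. Most of our work goes into the following statement.

\begin{theorem}\label{t:gain}
There are constants $\alpha,C>0$ such that for every large $m$ some graph $G$ satisfies
\[ \chi(G)\ge m+\lfloor\alpha\log m\rfloor \qquad\text{and}\qquad R(G)\le C\,R(m). \]
\end{theorem}

Here is the idea. Suppose each vertex of a $K_m$ is adjacent to outside vertices of the same $j$ colours. Then $m+j$ colours are needed. As in the constructions of Tutte~\cite{Des} and Zykov~\cite{Zy}, we force this situation by taking many outside vertices, which we call \emph{hubs}, and gluing on a separate $K_m$ for each way of selecting them. Different vertices of the $K_m$ may use different hubs. So a constant proportion of the vertices of a host colouring remain available for the $K_m$, and the Ramsey number should grow by only a constant factor.

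The difficulty is that $G$ must be fixed in advance, while we have no control over how a monochromatic $K_m$ meets the neighbourhoods of given hubs. We attach most of each $K_m$ in large parts and the rest one vertex at a time, and we treat the two kinds of attachment by different methods. The proof of Theorem~\ref{t:gain} has five steps.

\medskip\noindent
\textbf{Step 1:} We define $G$ and bound its chromatic number. In the other steps we consider a colouring of $K_{CR(m)}$ with no monochromatic~$G$.

\medskip\noindent
\textbf{Step 2:} We show that no large set is nearly monochromatic.

\medskip\noindent
\textbf{Step 3:} We find a set $W'$ containing a constant proportion of the vertices, and a set $U$ of candidate hubs, such that few vertices of $U$ have very low red density to any given large subset of~$W'$.

\medskip\noindent
\textbf{Step 4:} We find systems of hubs in $U$ to which the large parts of many red copies of $K_m$ in $W'$ can be attached.

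\medskip\noindent
\textbf{Step 5:} We choose these systems at random and attach the remaining vertices. This gives a red $G$, which is a contradiction.

\medskip
We use Hall's theorem and the following standard facts.
\begin{itemize}
\item A colouring of $\binom{x+y}{y}$ vertices has a red $K_x$ or a blue $K_y$~\cite{ES}, and $2^{k/2}\le R(k)\le 4^k$ for $k\ge 3$~\cite{Er47,ES}.
\item For some $c_0>0$, every $0<\delta\le1/2$ and all $N$ large in terms of $\delta$, a colouring of $K_N$ with at most $\delta\binom N2$ blue edges has a monochromatic clique of order at least $c_0\log N/(\delta\log(1/\delta))$~\cite{ESz}.
\item The mean of $\nu$ independent trials with values in $\{0,1\}$ exceeds its expectation by $\xi$ or more with probability at most $e^{-2\xi^2\nu}$, and likewise for deviations downwards. A hypergeometric variable with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$~\cite{Ho}.
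\end{itemize}

\begin{lemma}
Theorem~\ref{t:gain} implies Theorem~\ref{t:main}.
\end{lemma}
\begin{proof}
We first check that $R(k+1)/R(k)$ is bounded. Suppose a colouring of $A_0R(k)$ vertices has no red $K_k$ and no blue $K_{k+1}$. Every blue neighbourhood has fewer than $R(k)$ vertices, so at most a proportion $1/A_0$ of the edges are blue. If $A_0$ is a large constant and $k$ is large, the second fact above gives a monochromatic $K_{k+1}$, which is impossible. Hence $R(k+1)\le 2A_0R(k)$ for large $k$. Fix $A$ with $R(k+1)\le 2^AR(k)$ for all~$k$.

Let $x$ be a large integer and $J=\lfloor\frac{\alpha}{3}\log x\rfloor$. By telescoping,
\[
 \sum_{\sqrt x<k\le x}\log\frac{R(k)}{R(k-J)}\ \ge\ J\Bigl(\frac{x-J}{2}-2\sqrt x\Bigr)\ \ge\ 0.4\,Jx .
\]
Each term is at most $AJ$, so at least $0.15\,x/A$ terms are at least $J/4$. For such a $k$, apply Theorem~\ref{t:gain} with $m=k-J\ge x^{0.4}$. The resulting graph has chromatic number at least $k$, so it has a subgraph $G$ with $\chi(G)=k$. Then $R(G)\le C2^{-J/4}R(k)\le k^{-\alpha/13}R(k)$.
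\end{proof}

\section{Step 1: Constructing the graph}
From now on $m$ is large, and asymptotic notation refers to $m\to\infty$. We make no attempt to optimise the constants
\[
 \eps=10^{-7},\qquad t=4/\eps,\qquad p=2^{-3t-3},\qquad
 \alpha=\frac1{200\,(10^6\log(1/p)+2)} .
\]
Define
\begin{gather*}
 j=\lfloor\alpha\log m\rfloor,\quad \gamma=4^{-j},\quad D=10^6j,\quad
 u=p^{-D}\gamma^{-1},\quad M=uD,\quad T=Mj+1,\\
 b=\lfloor10^{-4}m\rfloor,\quad n=\lfloor(1-2\gamma)m/u\rfloor,\quad
 s=\lfloor4j\gamma m\rfloor,\quad F=s(2m)^j+1 .
\end{gather*}
These satisfy
\[
 u\le m^{0.005},\quad M\le m^{0.01},\quad T\le m^{0.02},\quad
 s=m^{1-2\alpha+o(1)},\quad \log F=O(\log^2m).
\]
Split $[m]$ into \emph{parts} $P_1,\ldots,P_u$ of size $n$ and a remainder $P_0$. Then $|P_0|\le2\gamma m+u\le3\gamma m$. We call the elements of $[m]$ \emph{positions}.

A \emph{grouping} is an ordered partition $\tau=(\tau(1),\ldots,\tau(u))$ of $[M]$ into $u$ \emph{groups} of size~$D$.

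\begin{lemma}\label{l:groupings}
There are groupings $\tau_1,\ldots,\tau_T$ with the following property. Given any $I_1,\ldots,I_j\subseteq[M]$, each of size at least $M/40000$, there is one of these groupings in which all but at most $\gamma u$ groups meet every $I_l$ in at least $j$ elements.
\end{lemma}
\begin{proof}
Fix $I_1,\ldots,I_j$. In a random grouping, the intersection of a given group with $I_l$ has hypergeometric size with mean at least $25j$. So the group fails with probability at most $je^{-3j}\le\gamma/2$, and the grouping fails with probability at most $1/2$. If we take $T$ independent groupings, the probability that they all fail for some $I_1,\ldots,I_j$ is at most $2^{Mj-T}<1$.
\end{proof}

Fix these groupings. A \emph{frame} is a sequence $B_1,\ldots,B_M$ of disjoint cliques of order $b$, and a \emph{transversal} of the frame is an element $h=(h_1,\ldots,h_M)$ of $B_1\times\cdots\times B_M$. We begin $G$ with $F$ disjoint frames, whose vertices are the hubs. An \emph{attachment} consists of
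\begin{itemize}
\item a frame, a transversal $h$ of it, and a grouping $\tau\in\{\tau_1,\ldots,\tau_T\}$;
\item a set $E$ with $P_0\subseteq E\subseteq[m]$ and $|E|\le4\gamma m$;
\item a list of $j$ \emph{extra hubs} for each position in $E$.
\end{itemize}
The $j|E|\le s$ extra hubs must lie in distinct frames, all different from the frame of $h$. A position in $E$ \emph{requires} its $j$ extra hubs. A position in $P_i\setminus E$ requires the hubs $h_a$ with $a\in\tau(i)$.

To finish $G$, add a new $K_m$ for each attachment, label its vertices by the positions, and join each vertex to the hubs that its position requires. There are at most $FTb^M(m+1)^s(FMb)^s$ attachments, so the order of $G$ is
\begin{equation}\label{e:order}
 |G|=2^{O(s\log^2m)}=2^{o(m)} .
\end{equation}

\begin{lemma}
$\chi(G)\ge m+j$.
\end{lemma}
\begin{proof}
Suppose $G$ is properly coloured with $m+j-1\le2m$ colours. Call a colour \emph{popular} in a frame if it occurs on at least $M/40000$ of the cliques of the frame. Each clique has $b$ colours, so each frame has at least $b-m/20000\ge j$ popular colours. By the choice of $F$, some $j$ colours, say $1,\ldots,j$, are popular in $s+1$ frames.

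In the first of these frames, let $I_l$ be the set of indices of the cliques containing colour $l$. Take the grouping $\tau$ from Lemma~\ref{l:groupings}. In each group that meets every $I_l$ in at least $j$ elements, we can choose distinct representatives of $I_1,\ldots,I_j$. So there is a transversal $h$ that has all the colours $1,\ldots,j$ on each such group. Let $E$ consist of $P_0$ and the parts corresponding to the other groups. Then $|E|\le3\gamma m+\gamma un\le4\gamma m$. Using the other $s$ frames, give each position in $E$ extra hubs of colours $1,\ldots,j$.

The $K_m$ belonging to this attachment avoids $j$ colours, and only $m-1$ colours remain.
\end{proof}

We now say what is needed to find a red copy of $G$. Suppose the hubs have been placed on vertices of a coloured complete graph. A red clique $Q$ \emph{serves} an attachment if the positions can be assigned to distinct vertices of $Q$, each joined in red to the hubs that the position requires.

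\begin{lemma}\label{l:finish}
Suppose the hubs are placed on distinct vertices, the cliques of the frames are red, and each attachment is served by at least $|G|$ pairwise disjoint red cliques. Then there is a red~$G$.
\end{lemma}
\begin{proof}
Embed the copies of $K_m$ one at a time. Fewer than $|G|$ vertices have been used at each stage, so some clique serving the next attachment is untouched.
\end{proof}

Finally, let $h$ be any $M$-tuple of vertices. A set $Q$ \emph{fits} $(h,\tau)$ if it has $u$ disjoint subsets of size $n$, the $i$th of which is completely red to $\{h_a : a\in\tau(i)\}$.

\section{Step 2: Excluding nearly monochromatic sets}
We start with a simple regularisation.

\begin{lemma}\label{l:shrink}
Let $0<q'<q$ and $0<\beta,\delta<1$. Let $U$ and $Y$ be nonempty sets with $d(h,Y)\ge q$ for all $h\in U$. Then there are $U'\subseteq U$ and $Y'\subseteq Y$ with
\[ |U'|\ge\delta^{1/\beta}|U|,\qquad |Y'|\ge(q-q')|Y|, \]
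such that for every $Z\subseteq Y'$ with $|Z|\ge\beta|Y|$, fewer than $\delta|U'|$ vertices $h\in U'$ have $d(h,Z)<q'$.
\end{lemma}
\begin{proof}
Start with $U'=U$ and $Y'=Y$. While some $Z$ violates the last condition, delete $Z$ from $Y'$ and keep in $U'$ only the vertices with $d(h,Z)<q'$. This happens at most $1/\beta$ times. A surviving vertex has at most $q'|Y|+|Y'|$ red neighbours in $Y$, which gives the bound on~$|Y'|$.
\end{proof}

The next lemma finds $G$ when there are cliques much larger than $K_m$. Its last paragraph is a form of dependent random choice (see~\cite{FS}).

\begin{lemma}\label{l:dense}
Let $X$ be a set of at least $2^{m/40}$ vertices such that
\begin{enumerate}
\item every vertex of $X$ has at least $0.9\,|X|$ red neighbours in $X$;
\item every subset of size at least $|X|/2$ contains a red $K_{16m}$;
\item every subset of size at least $|X|^{1/2}$ contains a red $K_b$.
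\end{enumerate}
Then $X$ contains a red~$G$.
\end{lemma}
\begin{proof}
Let $\cQ$ be a family of disjoint red copies of $K_{16m}$ covering at least half of $X$. Consider one $Q\in\cQ$, and split it into sets $Q_1,Q_2$ of size $8m$. By (1) and Markov's inequality, the set $U_Q$ of vertices of $X$ with red density at least $3/4$ to both $Q_1$ and $Q_2$ has size at least $|X|/5$. We will use Lemma~\ref{l:shrink} with $q=3/4$ and $q'=1/2$, so that $|Y'|\ge2m$.

First apply it to $U_Q$ and $Q_2$, with $\beta=2^{-j-2}$ and $\delta_1=2^{-\log^4m}$. We obtain $U'\subseteq U_Q$ with $|U'|\ge2^{-2^{j+2}\log^4m}|X|/5$. Expose a random $j$-tuple from $U'$ one entry at a time. With probability at least $1-j\delta_1$, each entry is red to at least half of the common red neighbours in $Y'$ of the earlier entries. In that case the tuple has at least $2^{1-j}m\ge4\gamma m$ common red neighbours in~$Q_2$.

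Next apply the lemma repeatedly to the uncovered part of $U'$ and to $Q_1$, with $\beta=2^{-D-3}$ and $\delta_2=2^{-m^{0.1}}$. This gives disjoint sets $V_1,V_2,\ldots$ covering at least half of $U'$, each of size at least $2^{-m^{0.2}}|X|$. For any $\tau$ and a random $h\in V_i^M$, the set $Q_1$ fits $(h,\tau)$ with probability at least $1-M\delta_2$. To see this, choose the $u$ subsets in turn inside the set $Y'$ belonging to $V_i$. At least $m$ of its vertices are always unused. Unless some entry of $h$ is exceptional, the next group has at least $2^{-D}m\ge n$ common red neighbours among them.

By (3), we can fix in each $V_i$ a family of disjoint labelled red copies of $K_b$ covering at least half of $V_i$. To place a frame, choose $i$ with probability proportional to $|V_i|$, and then choose $M$ cliques independently and uniformly from the family in $V_i$. A given hub lands on any given vertex with probability at most $4b/|U'|$. Conditional on $i$, a given transversal lands on any given $M$-tuple with probability at most $(2b/|V_i|)^M$.

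Now choose $Q\in\cQ$ uniformly, and then place the $F$ frames independently in this way. With probability $1-o(1)$ the hubs are distinct. The probability that $Q_1$ fails to fit some transversal with some $\tau_i$ is at most
\[ FTb^M(2b)^MM\delta_2=o(1). \]
The probability that some $j$ hubs from distinct frames have fewer than $4\gamma m$ common red neighbours in $Q_2$ is at most
\[ (FMb)^j(4b)^jj\delta_1=o(1). \]
If neither happens, then $Q$ serves every attachment: assign the positions in $E$ greedily in $Q_2$, and the others in~$Q_1$.

Fix an attachment, and let $w=M+j|E|$ be the number of hubs it lists. Conditional on $Q$, these land on any given tuple in $X^w$ with probability at most $\Lambda|X|^{-w}$, where
\[
 \log\Lambda=M(m^{0.2}+\log 2b)+s(2^{j+2}\log^4m+\log 20b)=o(m).
\]
Here we used $s2^j=m^{1-\alpha+o(1)}$. Call a tuple \emph{poor} if, with the hubs placed on it, fewer than $|G|$ members of $\cQ$ serve the attachment. Summing over poor tuples, the probability that the hubs land on one and $Q$ nevertheless serves the attachment is at most $\Lambda|G|/|\cQ|$. The total over all attachments is at most $\Lambda|G|^2/|\cQ|=o(1)$, by \eqref{e:order}. So some outcome satisfies the hypotheses of Lemma~\ref{l:finish}.
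\end{proof}

For the rest of the paper we assume that our colouring has no monochromatic $G$. Part (b) of the next lemma follows the argument of Erd\H os and Szemer\'edi~\cite{ESz}.

\begin{lemma}\label{l:nosparse}
\textup{(a)} Every set of at least $2^{m/20}$ vertices contains a $K_b$ in each colour.

\noindent\textup{(b)} Every set $Y$ of at least $2^{m/5}$ vertices has $d(Y,Y)>\eps$.
\end{lemma}
\begin{proof}
Note that $\binom{16m+b}{b}\le2^{19b}\le2^{m/80}$.

(a) By symmetry, suppose that a set of at least $2^{m/20}$ vertices has no blue $K_b$. While some vertex is blue to at least $1/20$ of the current set, pass to its blue neighbourhood in that set. This happens fewer than $b$ times, and ends with a set $X$ of size at least $2^{m/40}$ that satisfies (1) of Lemma~\ref{l:dense}. Every subset of $X$ of size at least $2^{m/80}$ contains a red $K_{16m}$, so (2) and (3) hold as well. This gives a red~$G$.

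(b) Suppose $d(Y,Y)\le\eps$, and let $X$ be the set of vertices of $Y$ with at most $2\eps|Y|$ red neighbours in $Y$. Then $|X|\ge|Y|/2$. We check the hypotheses of Lemma~\ref{l:dense} for blue. Condition (1) is clear and (3) follows from (a).

For (2), let $X'\subseteq X$ with $|X'|\ge|X|/2$, let $B$ be a largest blue clique in $X'$, and suppose $|B|<16m$. Red degrees in $X'$ are at most $8\eps|X'|$. So at least half of the vertices of $X'$ have at most $256\eps m<b$ red neighbours in $B$. There are at most $2^{m/80}$ subsets of $B$ of size less than $b$. Hence at least $2^{m/20}$ vertices of $X'\setminus B$ have the same red neighbourhood $S$ in $B$, with $|S|<b$. By (a) they contain a blue $K_b$. Together with $B\setminus S$ this is a blue clique larger than $B$, a contradiction. So (2) holds and there is a blue~$G$.
\end{proof}

\section{Step 3: Finding candidate hubs}
Put
\[
 L=\lceil2/\alpha\rceil,\qquad \sigma=\frac1{L+2},\qquad
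 \lambda_l=m^{l\sigma}\quad(0\le l\le L),\qquad \theta=2^{-m/\log m}.
\]
Since $2\sigma<\alpha$, we have
\begin{equation}\label{e:room}
 s\log^2m=o(\lambda_L),\qquad \lambda_L=m^{1-2\sigma}.
\end{equation}
Define positive constants, in the order $\rho_t,\ldots,\rho_1,\rho$, by
\[
 \rho_t=\frac1{2t},\qquad \rho_i=\frac1{2t}(\rho_{i+1}\cdots\rho_t)^{L+1},\qquad
 \rho=(\rho_1\cdots\rho_t)^{L+1}.
\]
The constant in Theorem~\ref{t:gain} is $C=\lceil(p\rho)^{-2}\rceil$.

Our colouring has $CR(m)$ vertices. Suppose some set $W$ of at least $p\rho\,CR(m)$ vertices has no blue $K_m$. Then every subset of $W$ of size at least $p\rho|W|\ge R(m)$ contains a red $K_m$. If there is no such set, exchange the colours and let $W$ be the whole vertex set. In both cases $N=|W|\ge2^{m/2}$, and
\begin{equation}\label{e:hered}
 \text{every subset of $W$ of size at least $p\rho N$ contains a red $K_m$.}
\end{equation}

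The next lemma is a relative of the dichotomy between sparse sets and pairs of sets with no sparse subpair, used by Erd\H os and Hajnal~\cite{EH} and by Graham, R\"odl and Ruci\'nski~\cite{GRR}. Because of \eqref{e:hered}, we need one of the two sets to remain a constant proportion of~$W$.

\begin{lemma}\label{l:hubs}
There are $U,W'\subseteq W$ with $|U|\ge2^{-o(m)}N$ and $|W'|\ge\rho N$ such that, whenever $0\le l\le L$ and $Z\subseteq W'$ has size at least $\theta N$, fewer than $2^{-\lambda_l}|U|$ vertices $h\in U$ have $d(h,Z)<2^{-3t\lambda_l}$.
\end{lemma}
\begin{proof}
Say that $Z$ is \emph{$l$-thin} for $A$ if $|Z|\ge\theta N/2$ and there is a \emph{witness} $A^*\subseteq A$ with
\[
 |A^*|\ge2^{-2\lambda_l}|A|\qquad\text{and}\qquad d(x,A^*)\le2^{1-3t\lambda_l}\quad\text{for all }x\in Z .
\]
We carry out at most $t$ stages. Stage $i$ starts with a set $A\subseteq W$ of size $2^{-o(m)}N$ and with $Y=Y_{i-1}$. For the first stage, $A=Y_0=W$.

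In stage $i$ we go through the levels $l=L,L-1,\ldots,0$. At level $l$ we look for $A'\subseteq A$ and $Y'\subseteq Y$ such that
\begin{equation}\label{e:level}
 |A'|\ge2^{-2t\lambda_l}|A|,\quad |Y'|\ge\rho_i|Y|,\quad
 \text{no subset of $Y'$ is $l$-thin for $A'$.}
\end{equation}
If they exist, we replace $(A,Y)$ by $(A',Y')$ and continue. If not, the stage \emph{halts}, and we record $A_i=A$, $Y_i=Y$ and $l_i=l$. The second set shrinks by a factor of at least $\rho_i^{L+1}$ in stage $i$, so it always has size at least $\rho N$.

Suppose a stage passes every level, and let $(U,W')$ be its final pair. Let $(A',Y')$ be the pair chosen at level $l$. Since $2t\sum_{l'<l}\lambda_{l'}\le\lambda_l$, we have $|U|\ge2^{-\lambda_l}|A'|$. If the conclusion of the lemma failed for $l$ and $Z$, the offending vertices would form a set $A^*\subseteq A'$ with $|A^*|\ge2^{-2\lambda_l}|A'|$ and $d(A^*,Z)<2^{-3t\lambda_l}$. By Markov's inequality, half of $Z$ would be $l$-thin for $A'$, contrary to \eqref{e:level}. So $U$ and $W'$ are as required.

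It remains to say how stage $i+1$ starts when stage $i<t$ halts, and to show that not all $t$ stages can halt. Between stages we will replace each recorded set $A_r$ by a witness at level $l_r$. This happens fewer than $t$ times, so $A_r$ always keeps a proportion at least $2^{-2t\lambda_{l_r}}$ of the set first recorded.

For each $r\le i$, take a maximal family of disjoint subsets of $Y_r$ that are $l_r$-thin for the current $A_r$. It has at most $2/\theta$ members. Because stage $r$ halted, the number of vertices of $Y_r$ that it leaves uncovered is less than $\rho_r|Y_r|\le|Y_i|/(2t)$. So at least half of $Y_i$ is covered by all $i$ families. We can therefore choose one member from each family so that their intersection has size at least $(\theta/2)^i|Y_i|/2=2^{-o(m)}N$. This intersection is the starting set $A$ of stage $i+1$. We replace each $A_r$ by a witness for the member chosen from its family.

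If all $t$ stages halt, we end with sets $A_1,\ldots,A_t$ of size $2^{-o(m)}N$. For $r<i$ and $x\in A_i$,
\[
 d(x,A_r)\le2^{1-3t\lambda_{l_r}}\cdot2^{2t\lambda_{l_r}}\le\eps/4 .
\]
Choose independent random subsets $S_i\subseteq A_i$ of size $\lceil2^{m/5}\rceil$. They are disjoint with probability $1-o(1)$. The expectation of $t^{-2}\sum_{r,i}d(S_r,S_i)$ is at most $1/t+\eps/4=\eps/2$. So for some choice their union contradicts Lemma~\ref{l:nosparse}(b).
\end{proof}

Fix $U$ and $W'$. The case $l=0$, $Z=W'$ of the lemma shows that
\[ U^+=\{h\in U : d(h,W')\ge8p\} \]
contains more than half of~$U$.

\section{Step 4: Attaching the large parts}
An $M$-tuple $h$ is \emph{rich} for $\tau$ if $W'$ contains at least $2^{-\sqrt m}N$ pairwise disjoint red copies of $K_m$ that fit $(h,\tau)$. A frame of red cliques is \emph{good} if each of its transversals is rich for each of $\tau_1,\ldots,\tau_T$.

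To find good frames we classify vertices by their neighbours in a random sample, a device familiar from property testing~\cite{GGR}.

\begin{lemma}\label{l:frames}
Every $U_0\subseteq U^+$ with $|U_0|\ge|U|/4$ contains a good frame.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l:shrink} to $U_0$ and $W'$ with $q=8p$, $q'=4p$, $\beta=2p/M$ and $\delta=2^{-m^{1/4}-1}$. We obtain $U'\subseteq U_0$ of size $2^{-o(m)}N$ and $Y'\subseteq W'$ with $|Y'|\ge4p|W'|$. Put
\[ \kappa=p^M,\qquad \eta=2^{-m^{0.1}},\qquad \nu=\lceil m^{0.2}\rceil . \]
We claim that for $0\le i\le T$ there are $U_1,\ldots,U_M\subseteq U'$, each of size at least $2^{-im^{0.21}}|U'|$, such that all but a proportion $(12/\kappa)^i\eta$ of the tuples in $U_1\times\cdots\times U_M$ are rich for each of $\tau_1,\ldots,\tau_i$. For $i=0$ take $U_a=U'$ for all $a$. Suppose the claim holds for some $i<T$. Write $\tau=\tau_{i+1}$, and let $\mu$ be the uniform measure on $U_1\times\cdots\times U_M$.

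\emph{Choosing a family of cliques.} Let $Z_a=\{x\in Y' : d(x,U_a)<2p\}$. If $Z_a$ is nonempty, at least half of the vertices of $U_a$ have red density less than $4p$ to it. As $|U_a|\ge2^{-m^{1/4}}|U'|$, the choice of $U'$ and $Y'$ gives $|Z_a|<\beta|W'|$. So at least $2p|W'|$ vertices of $Y'$ lie in no $Z_a$. By \eqref{e:hered} they contain a family $\cQ$ of at least $p\rho N/m$ disjoint red copies of~$K_m$.

Let $n'=\lfloor(1-\gamma)m/u\rfloor$. Say that $Q$ \emph{fits $h$ with room} if it fits $(h,\tau)$ with $n'$ in place of $n$. For each $Q\in\cQ$, the tuples that $Q$ fits with room have measure at least $\kappa$. Indeed, every nonempty $Z\subseteq Q$ has $d(U_a,Z)\ge2p$, so a random $h_a\in U_a$ has $d(h_a,Z)\ge p$ with probability at least $p$. Choose the $u$ subsets in turn, exposing the entries of $h$ one at a time. At least $\gamma m$ vertices of $Q$ are always unused. With conditional probability at least $p^D$, the next group has at least $p^D\gamma m=m/u\ge n'$ common red neighbours among them.

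\emph{Sampling.} Choose $Q\in\cQ$ uniformly, and then $\nu$ independent uniform points of $Q$. For nonempty $I\subseteq[u]$, let $S_I(h)$ be the set of vertices of $Q$ that are completely red to $\{h_a : a\in\tau(r)\}$ for at least one $r\in I$. By Hall's theorem, $Q$ fits $(h,\tau)$ exactly when $|S_I(h)|\ge|I|n$ for all $I$. Let $\cP$ be the set of $h$ such that, for every nonempty $I$, a proportion at least $|I|(n+n')/(2m)$ of the sample lies in $S_I(h)$.

The margin $\xi=(n'-n)/(2m)$ is at least $\gamma/(3u)\ge m^{-0.02}$, so $2^ue^{-2\xi^2\nu}\le\eta$. Hence, for fixed $Q$ and $h$, the probability that $h\in\cP$ is at least $1-\eta$ if $Q$ fits $h$ with room, and at most $\eta$ if $Q$ does not fit $(h,\tau)$. In particular $\E\,\mu(\cP)\ge\kappa/2$.

A tuple that is not rich for $\tau$ is fitted by a proportion at most $2^{-\sqrt m}m/(p\rho)\le\eta$ of $\cQ$. It therefore lies in $\cP$ with probability at most $2\eta$. If $\cB$ is the set of tuples that fail to be rich for at least one of $\tau_1,\ldots,\tau_{i+1}$, then
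\[ \E\,\mu(\cP\cap\cB)\le(12/\kappa)^i\eta+2\eta\le3(12/\kappa)^i\eta . \]

\emph{Choosing a cell.} Partition each $U_a$ into at most $2^\nu$ classes according to red neighbours in the sample. Call a product of classes a \emph{cell}. Then $\cP$ is a union of cells. Discard the cells whose $a$th side, for some $a$, has fewer than $\kappa2^{-\nu}|U_a|/(4M)$ vertices. These have total measure at most $\kappa/4$, so the remaining cells of $\cP$ have expected measure at least $\kappa/4$. Comparing the two expectations, for some outcome one of the remaining cells has a proportion at most $(12/\kappa)^{i+1}\eta$ of its tuples in $\cB$. Since $\kappa2^{-\nu}/(4M)\ge2^{-m^{0.21}}$, the sides of this cell prove the claim for $i+1$.

Now take the sets $U_a$ given by the claim for $i=T$. By Lemma~\ref{l:nosparse}(a), at least half of each $U_a$ can be covered by disjoint red copies of $K_b$. Let $B_a$ be a random one of them, independently for each $a$. A vertex of $U_a$ lies in $B_a$ with probability at most $2b/|U_a|$. So $B_1,\ldots,B_M$ are disjoint with probability $1-o(1)$. The expected number of transversals that fail to be rich for some $\tau_i$ is at most
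\[ (2b)^M(12/\kappa)^T\eta=2^{O(m^{0.03})-m^{0.1}}=o(1). \]
Thus some choice is a good frame.
\end{proof}

\section{Step 5: Attaching the remaining vertices}
We first show that random vertices of $U$ are very likely to work as extra hubs.

\begin{lemma}\label{l:extra}
Let $\cS_0$ be a family of at least $2^{-\sqrt m}N$ disjoint $m$-subsets of $W'$, each labelled by the positions. Let $e_1,\ldots,e_w$ be positions, not necessarily distinct, with $w\le s$. Let $z_1,\ldots,z_w$ be independent uniform vertices of $U$. With probability at least $1-(L+2)^s2^{-\lambda_L}$, there are at least $\theta N$ members of $\cS_0$ in which, for every $i$, the vertex labelled $e_i$ is joined in red to~$z_i$.
\end{lemma}
\begin{proof}
Let $\cS_i$ consist of the members of $\cS_{i-1}$ whose vertex labelled $e_i$ is red to $z_i$. If $|\cS_{i-1}|\ge\theta N$, let $X_i$ be the largest $\lambda_l$ for which $|\cS_i|<2^{-3t\lambda_l}|\cS_{i-1}|$. Put $X_i=0$ if there is no such $l$, or if $|\cS_{i-1}|<\theta N$.

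Apply Lemma~\ref{l:hubs} to the set of vertices labelled $e_i$ in the members of $\cS_{i-1}$. It shows that, given $z_1,\ldots,z_{i-1}$, the probability that $X_i=\lambda_l$ is at most $2^{-\lambda_l}$. So the conditional expectation of $2^{X_i}$ is at most $L+2$. By Markov's inequality, $\sum_iX_i\ge\lambda_L$ has probability at most $(L+2)^s2^{-\lambda_L}$.

Suppose $\sum_iX_i<\lambda_L$. Then no $X_i$ equals $\lambda_L$, so whenever $|\cS_{i-1}|\ge\theta N$ we have
\[ |\cS_i|\ge2^{-3tm^\sigma(X_i+1)}|\cS_{i-1}| . \]
Also $3tm^\sigma(\lambda_L+s)+\sqrt m=O(m^{1-\sigma})$, which is less than $m/\log m$. By induction, $|\cS_i|\ge\theta N$ for every~$i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gain}]
By Lemma~\ref{l:frames} there is a family of disjoint good frames in $U^+$ covering at least a quarter of $U$. It has at least $|U|/(4Mb)$ members. Label the vertices of each. Place each of the $F$ frames of $G$ on a uniformly random member, independently. With probability $1-o(1)$ the members chosen are distinct.

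Fix an attachment, with transversal $h$ and grouping $\tau$, and condition on the placement of the frame of $h$. Since that frame is good, $W'$ contains a family $\cS_0$ of at least $2^{-\sqrt m}N$ disjoint red copies of $K_m$ that fit $(h,\tau)$. Label each of them so that, for every $i\in[u]$, the positions in $P_i$ are red to $\{h_a : a\in\tau(i)\}$.

The extra hubs belong to distinct other frames. They are therefore placed independently, and each lands on any given vertex of $U$ with probability at most $4Mb/|U|$. By Lemma~\ref{l:extra}, the probability that fewer than $\theta N$ members of $\cS_0$ serve the attachment is at most
\[ \bigl(4Mb(L+2)\bigr)^s\,2^{-\lambda_L} . \]
There are fewer than $|G|$ attachments. By \eqref{e:order} and \eqref{e:room}, the sum of these probabilities is $2^{O(s\log^2m)-\lambda_L}=o(1)$.

Since $\theta N\ge|G|$, some placement satisfies the hypotheses of Lemma~\ref{l:finish}. So there is a red $G$, contrary to our assumption. Hence $R(G)\le CR(m)$, and Step~1 gave $\chi(G)\ge m+j$.
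\end{proof}

\begin{thebibliography}{99}

\bibitem{Bloom} T.~F. Bloom, Erd\H os problems, \texttt{https://www.erdosproblems.com/87}.

\bibitem{Chung} F.~R.~K. Chung, Open problems of Paul Erd\H os in graph theory, \emph{J. Graph Theory} \textbf{25} (1997), 3--36.

\bibitem{Des} B. Descartes, Solution to advanced problem 4526, \emph{Amer. Math. Monthly} \textbf{61} (1954), 352--353.

\bibitem{Er47} P. Erd\H os, Some remarks on the theory of graphs, \emph{Bull. Amer. Math. Soc.} \textbf{53} (1947), 292--294.

\bibitem{Er95} P. Erd\H os, Some of my favourite problems in number theory, combinatorics, and geometry, \emph{Resenhas} \textbf{2} (1995), 165--186.

\bibitem{EH} P. Erd\H os and A. Hajnal, Ramsey-type theorems, \emph{Discrete Appl. Math.} \textbf{25} (1989), 37--52.

\bibitem{ES} P. Erd\H os and G. Szekeres, A combinatorial problem in geometry, \emph{Compositio Math.} \textbf{2} (1935), 463--470.

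\bibitem{ESz} P. Erd\H os and E. Szemer\'edi, On a Ramsey type theorem, \emph{Period. Math. Hungar.} \textbf{2} (1972), 295--299.

\bibitem{FM} R.~J. Faudree and B.~D. McKay, A conjecture of Erd\H os and the Ramsey number $r(W_6)$, \emph{J. Combin. Math. Combin. Comput.} \textbf{13} (1993), 23--31.

\bibitem{FS} J. Fox and B. Sudakov, Dependent random choice, \emph{Random Structures Algorithms} \textbf{38} (2011), 68--99.

\bibitem{GGR} O. Goldreich, S. Goldwasser and D. Ron, Property testing and its connection to learning and approximation, \emph{J. ACM} \textbf{45} (1998), 653--750.

\bibitem{GRR} R.~L. Graham, V. R\"odl and A. Ruci\'nski, On graphs with linear Ramsey numbers, \emph{J. Graph Theory} \textbf{35} (2000), 176--192.

\bibitem{Ho} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} \textbf{58} (1963), 13--30.

\bibitem{Zy} A.~A. Zykov, On some properties of linear complexes, \emph{Mat. Sbornik N.S.} \textbf{24(66)} (1949), 163--188.

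\end{thebibliography}

\end{document}
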